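\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage,hyperref}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathrm{h}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\KL}{\mathrm{D}_{\mathrm{KL}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
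\newtheorem{definition}[lemma]{Definition}

\title{The Freiman--Ruzsa Theorem Below the $\log K\log\log K$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a finite subset $A$ of an abelian group with $|A+A|\le K|A|$ is covered by $e^{f(K)}$ translates of a convex coset progression of dimension $O(\log 3K)$ and size at most $e^{f(K)}|A|$, where $f(K)=O(\log(3K)(\log\log 3K)^{19/20})$. Raghavan obtained $O(\log(3K)\log\log(3K))$ both for the dimension and for $f(K)$. The Polynomial Freiman--Ruzsa conjecture, which remains open, asks for $f(K)=O(\log 3K)$. The main step is a construction of approximately additive real-valued functions from small entropic doubling.
\end{abstract}

\section{Introduction}
A finite nonempty subset $A$ of an abelian group $G$ has \emph{doubling at most $K$} if $|A+A|\le K|A|$. Work of Freiman \cite{Fr}, Ruzsa \cite{Ru}, and Green and Ruzsa \cite{GR} describes such sets in terms of convex coset progressions (Definition \ref{def:prog}). We study how efficient this description can be made.

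\begin{question}\label{q}
How small can $f(K)$ be, if every set $A$ with doubling at most $K$ is to lie in $e^{f(K)}$ translates of a convex coset progression whose dimension is at most $f(K)$ and whose size is at most $e^{f(K)}|A|$?
\end{question}

The bound in \cite{GR} is polynomial in $K$. Sanders \cite{S1} obtained a power of $\log K$, and with an idea of Konyagin brought the exponent down to $3+o(1)$ \cite{S2}. The best previous bound, and the work closest to ours, is the following.

\begin{theorem}[Raghavan \cite{Ra}]
One can take $f(K)=O(\log(3K)\log\log(3K))$.
\end{theorem}

As explained in \cite[Section 5]{Ra}, this is the natural limit of arguments that locate the progression through almost-periods. A $d$-dimensional Gaussian has entropic doubling of order $d$, but passing to its almost-periods costs entropy of order $d\log d$. We go below this limit.

\begin{theorem}\label{main}
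Let $A\subseteq G$ have doubling at most $K$. Then $A$ is covered by $e^{f(K)}$ translates of a convex coset progression of dimension $O(\log 3K)$ and size at most $e^{f(K)}|A|$, where
\[f(K)=O\bigl(\log(3K)\,(\log\log(3K))^{19/20}\bigr).\]
\end{theorem}

The dimension has the optimal order. The exponent $19/20$ has not been optimized, but our method does not reach the expected answer to Question \ref{q}.

\begin{conjecture}[Polynomial Freiman--Ruzsa conjecture]\label{pfr}
One can take $f(K)=O(\log 3K)$.
\end{conjecture}

Gowers, Green, Manners and Tao \cite{GGMT,GGMT2} settled the case of bounded torsion. Through the reduction in \cite{GMT}, their work gives the weak form of the conjecture in $\Z^D$, which we use at the end of our proof.

\begin{theorem}[{\cite[Theorem 1.3]{GGMT}}]\label{weak}
If $A\subseteq\Z^D$ has doubling at most $K$, then an affine subspace of dimension $O(\log K)$ contains at least $K^{-O(1)}|A|$ points of $A$.
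\end{theorem}

\subsection{Related Problems}
In Conjecture \ref{pfr} one may restrict the convex bodies to ellipsoids \cite{Man}, but not to boxes \cite{LR}. Jing and Tran \cite{JT} have announced convex models, with quasipolynomial bounds, for approximate groups that need not be abelian. For recent progress on finding structure inside a bounded sumset of $A$, see \cite{Fei,HKL}. We prove no containment of that kind.

\section{Notation and Strategy of Proof}
\subsection{Definitions and Notation}
\begin{definition}\label{def:prog}
A \emph{convex coset progression} of dimension $k$ is a set $H+\phi(Q\cap\Z^k)$, with $H\le G$ a finite subgroup, $Q\subseteq\R^k$ a symmetric convex body, and $\phi:\Z^k\to G$ a homomorphism.
\end{definition}

We write $a\lesssim b$ for $a\le Cb$ with $C$ absolute. Put $d=\log(3K)$, which we may assume to be large, and
\[\ell=\log d,\qquad \lambda=\ell^{1/20},\qquad \eta=\lambda^{-15},\qquad p=d\lambda^{12}.\]
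Fix $\eps$ such that $1/\eps$ is a power of two and $t:=\log(1/\eps)=\lambda^{13}+O(1)$. Then $1/\eps=d^{o(1)}$, while $1/\eps$ exceeds any fixed power of $\ell e^{\lambda^{12}}$.

Entropy, differential entropy, mutual information and Kullback--Leibler divergence are denoted by $\bbH$, $\h$, $\I$ and $\KL$. The variable $U_A$ is uniform on $A$, and $Z$ is a standard Gaussian vector, independent of everything introduced before it. For vectors, $\Var$ is the trace of the covariance. Variables in discrete groups are finitely supported unless they arise by rounding. We write $nX$ for a sum of $n$ independent copies $X_1,\dots,X_n$ of $X$.

\begin{definition}
Using independent copies of $X$ and $Y$, set
\begin{gather*}
\d[X;Y]=\bbH(X-Y)-\tfrac12\bbH(X)-\tfrac12\bbH(Y),\\
c(Y;X)=\bbH(X+Y)-\bbH(X)=\I(Y;X+Y),\qquad D(X)=c(X;X).
\end{gather*}
For a conditioned variable $(X|W)$ we take independent copies of the pair $(X,W)$, and condition every entropy on all the copies of $W$.
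\end{definition}

\begin{definition}
A variable $Y$ is \emph{stable} if $\I(U_1,U_2;Y_1+Y_2)\le(1+\eta)\I(U;Y)$ for every $U$ jointly distributed with $Y$. Equivalently, $D(Y|U)\ge D(Y)-\eta\,\I(U;Y)$.
\end{definition}

The standard inequalities that we use are collected in the appendices.

\subsection{Strategy of Proof}
Suppose that $X$ is a discrete Gaussian in $\Z^r$, viewed in a quotient group $G$. The sum $nX$ has many almost-periods once $n$ is a large power of $d$, but it is then too large by a factor of up to $n^{r/2}$. If we also knew the coordinates $V\in\R^r$ of $X$, we could find almost-periods in $G\times\R^r$ and then undo the enlargement by restricting to $V=O(1)$. Our task is to construct such coordinates.

\textbf{Part 1: The Entropy Side.} As in \cite{GGMT,Ra}, we begin by minimizing a functional, which gives a stable variable. In Sections \ref{sec:circuit}--\ref{sec:dim} we show that the doubling of a long sum of stable variables is accounted for by approximately additive functions into $\R^r$, at the Gaussian rate of $\frac12\log2$ per dimension. One consequence is a sharp form of polynomial growth.

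\begin{proposition}\label{growth}
If $Y$ is stable and $D(Y)\le10d$, then $D(nY)\le D(Y)+O(d/\lambda)$ for every power of two $n\le d^{20}$.
\end{proposition}

These functions are accurate only to within $d^{-o(1)}$. In Section \ref{sec:lift} we correct them repeatedly and obtain the following.

\begin{proposition}\label{lift}
There are $r\lesssim d$, an integer $n\in[d^{10},2d^{10}]$, a number $d\le\Delta\lesssim d\lambda^{19}$, and a finitely supported variable $T=(X,V)$ in $G\times\R^r$ such that
\begin{gather*}
\d[(X,\lfloor V\rfloor);(U_A,0)]\le\Delta,\qquad \bbH(\lfloor nV\rfloor)\ge\tfrac r2\log n-\Delta,\\
\bbH(nX,\lfloor nV\rfloor)\le\log|A|+\tfrac r2\log n+\Delta .
\end{gather*}
\end{proposition}

\textbf{Part 2: The Fourier Side.} The two terms $\frac r2\log n$ cancel when we cut a Bohr set in $G\times\R^r$ down to a bounded range of $V$.

\begin{proposition}\label{structure}
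Given $T$ as in Proposition \ref{lift}, the set $A$ is covered by $e^{O(\Delta)}$ translates of a convex coset progression of dimension $O(d)$ and size at most $e^{O(\Delta)}|A|$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Propositions \ref{lift} and \ref{structure}]
For bounded $K$ use \cite{GR}. Otherwise combine the two propositions, noting that $d\lambda^{19}=d(\log d)^{19/20}$.
\end{proof}

\section{Stable Random Variables}
\begin{lemma}\label{exist}
Tuples and sums of independent stable variables are stable. For every $Y_0$ there is a stable $Y$ with $D(Y)\le(1+O(\eta))D(Y_0)$ and $\d[Y;Y_0]\lesssim D(Y_0)/\eta$.
\end{lemma}
\begin{proof}
In this proof $X_1,X_2$ may have different laws. Call the pair $(X_1,X_2)$ stable if
\[\I(U_1,U_2;X_1+X_2)\le\tfrac{1+\eta}2\bigl(\I(U_1;X_1)+\I(U_2;X_2)\bigr)\]
whenever $(X_1,U_1)$ and $(X_2,U_2)$ are independent. If $(X_1',X_2')$ is a second stable pair, independent of the first, and $U_i$ is attached to $(X_i,X_i')$, then
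\begin{align*}
\I(U_1,U_2;X_1+X_2,X_1'+X_2')&\le\I(U_1,U_2;X_1+X_2)+\I(U_1,X_1,U_2,X_2;X_1'+X_2')\\
&\le\tfrac{1+\eta}2\textstyle\sum_i\I(U_i;X_i,X_i').
\end{align*}
So stability passes to tuples. By data processing it passes to homomorphic images, and hence to sums.

Now minimize $\d[X_1;-X_2]+\eta\,\d[X_1;Y_0]+\eta\,\d[X_2;Y_0]$ over laws on the support of $Y_0$. The minimum is at most $(1+O(\eta))D(Y_0)$. Comparing the minimizer with $(X_1|U_1,X_2|U_2)$ and using (A2) shows that it is a stable pair. Adding to it a copy of the pair $(X_2,X_1)$ shows that $Y=X_1+X_2$ is stable. The fibring lemma (A3) and stability give
\[2\,\d[X_1;-X_2]\ge D(Y)+\d[X_1|Y;-X_2|Y]\ge D(Y)+(1-\eta)\,\d[X_1;-X_2].\]
This bounds $D(Y)$. Finally $\d[Y;Y_0]\le\d[X_1;Y_0]+c(X_2;X_1)\lesssim D(Y_0)/\eta$.
\end{proof}

\begin{lemma}\label{stable}
Let $Y$ be stable and let $n$ be a power of two.
\begin{enumerate}
\item[(i)] $D(X+Y)\le D(X)+\eta\,c(Y;X)$ for every independent $X$. In particular $D(2nY)\le(1+\eta)D(nY)$.
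\item[(ii)] $\I(U_1,\dots,U_n;nY)\le n^{2\eta}\,\I(U;Y)$ for every $U$.
\item[(iii)] If $\phi$ takes values in $[0,1]$, then $\P\bigl(|\E[\phi(nY)|Y_1]-\E\phi(nY)|\ge a\bigr)\le6e^{-2a^2\sqrt n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (A3), $D(X+Y)+D(Y|X+Y)\le D(X)+D(Y)$, and stability gives (i). Part (ii) follows by induction, since $(n/2)Y$ is stable. As the $U_i$ are independent, (ii) implies $\I(U_1;nY)\le n^{-1/2}\I(U;Y)$. Let $U$ indicate a deviation of at least $a$ with a given sign, and let $\pi$ be its probability. Pinsker's inequality gives $2a^2\pi\le\I(U_1;nY)\le n^{-1/2}\pi\log(e/\pi)$, which is (iii).
\end{proof}

The next lemma says that a sum cannot detect one distinguished summand.

\begin{lemma}\label{pivot}
Let $Y$ be stable with law $\mu$, and let $k_1\ge k_2^2$ be powers of two. Let $Q$ be a law for $(Y_1,\dots,Y_{k_1k_2})$ that is invariant under permutations fixing the first coordinate. Under $Q$, the sum $Y_1+\dots+Y_{k_1}$ is within
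\[O\Bigl(\sqrt{(1+\KL(Q\|\mu^{\otimes k_1k_2}))/k_2}\Bigr)\]
of $k_1Y$ in total variation.
\end{lemma}
\begin{proof}
Let $S_1,\dots,S_{k_2}$ be sums of disjoint sets of $k_1-1$ coordinates other than the first. For $\phi$ with values in $[0,1]$, put $\xi=k_2^{-1}\sum_i\phi(Y_1+S_i)-\E\phi(k_1Y)$. We must bound $\E_Q\xi$. Under the product law, Hoeffding's inequality given $Y_1$ and Lemma \ref{stable}(iii) show that $\E e^{ck_2\xi^2}\lesssim1$ for some absolute $c>0$. Now apply (A4).
\end{proof}

\section{A Circuit of Sums and Fibres}\label{sec:circuit}
We build a variable that involves $d^{O(1)}$ inputs but is not much larger than one of them. To do this we alternate sums with an entropic analogue of the intersections of translates used in \cite{CS}.

Let $J$ be the least even integer above $40\lambda^8$. Choose powers of two $n_1>m_1>n_2>\dots>n_J>m_J$, with $\log n_1=\lambda^{12}+O(1)$ and consecutive ratios in $[4\ell^2,8\ell^2]$. Put $L=e^{\lambda^{12}/2}$, so that $L\le n_J/2$ and $L^J\ge d^{20}$.

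Consider the rooted tree of height $J$ in which a vertex of height $s\ge1$ has $m_s$ \emph{groups} of $n_s$ children each. It has $N=d^{O(1)}$ leaves. Given leaf values $z\in G^N$, give each other vertex the sum of the values in its first group. Let $\rho(z)$ be the value of the root. Let $\Lambda(z)$ list, for every vertex, the differences between the sums of its groups. Both maps are homomorphisms. If the $z_j$ are independent copies of a possibly conditioned variable $F$, we write $\cC(F)=(\rho(z)|\Lambda(z))$.

A \emph{half-circuit} is obtained by deleting half of the members of every group, together with their descendants. We identify it with its set $\sigma$ of leaves. Once the $z_j$ with $j\notin\sigma$ are known, $\rho$ and $\Lambda$ agree up to known constants with the corresponding maps of the half-circuit.

\begin{lemma}\label{circuit}
Let $g=\bbH(n_1F)-\bbH(F)$. Then $c(F;\cC(F))\le g/\ell$ and $c(\cC(F);n_1F)\le g/\ell$, and the same holds for a half-circuit. Suppose that $F$ is unconditioned, and that $z'$ is a conditionally independent copy of $z$ given $\Lambda(z)$. Then $O=\rho(z)-\rho(z')$ satisfies $\bbH(O)\le\bbH(n_1F)+g/\ell$.
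\end{lemma}
\begin{proof}
Let $Y_s$ be the conditioned variable at a vertex of height $s$, and let $X_s=n_sY_{s-1}$. Thus $Y_0=F$, and $Y_s$ is a copy of $X_s$ conditioned on its differences with $m_s-1$ further copies.

For independent $S$, the quantity $c(S;Y_s)$ is the information about $S$ in $m_s$ copies of $X_s$, each shifted by $S$. It is therefore at most $m_sc(S;X_s)$. By (A1),
\[c(Y_{s-1};Y_s)\le\frac{m_s}{n_s-1}\bigl(\bbH(X_s)-\bbH(Y_{s-1})\bigr).\]
The successive differences carry decreasing amounts of information about the first copy of $X_s$, and one more difference would carry $c(Y_s;-X_s)$. Hence
\[c(Y_s;-X_s)\le\frac{\bbH(X_s)-\bbH(Y_s)}{m_s-1},\qquad c(X_{s+1};-X_s)\le n_{s+1}\,c(Y_s;-X_s).\]
We always have $\bbH(Y)-\bbH(X)\le c(Y;X)$. So each of the successive gaps $\bbH(X_1)-\bbH(Y_0)$, $\bbH(X_1)-\bbH(Y_1)$, $\bbH(X_2)-\bbH(Y_1),\dots$ is at most $1+\ell^{-2}$ times the one before. All the gaps are thus at most $2g$, and all the displayed costs are at most $2g/\ell^2$. The triangle inequality in (A1) gives the first two claims, with the stated sign because $J$ is even. Halving every $n_s$ does not affect this argument.

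For the last claim, let $\Xi_i$ consist of the sum of the $i$th group of the root and the part of $\Lambda(z)$ coming from the subtrees in that group. The $\Xi_i$ are independent. The variable $O$ is the difference between the $i$th group sums of $z$ and $z'$, so $\bbH(O|\Xi_i)\le\bbH(X_J)$. Therefore
\[m_J\bigl(\bbH(O)-\bbH(X_J)\bigr)\le\sum_i\I(O;\Xi_i)\le\I(O;z)=\bbH(O)-\bbH(Y_J).\]
This gives $\bbH(O)\le\bbH(X_J)+2g/(m_J-1)\le\bbH(X_1)+g/\ell$.
\end{proof}

\section{Finding Approximately Additive Functions}\label{sec:key}
\begin{proposition}\label{key}
Let $E$ be stable with $D(E)\le20d$, and let $m=\eps^{-50}$. There is a function $u$ from the support of $E$ to a Euclidean space with
\begin{equation}\label{uprops}
\E|u(E)|^2\lesssim1,\qquad|u|\le d^{O(1)},\qquad\E\Var\Bigl(\sum_{a\le m}u(E_a)\Bigm|mE\Bigr)\lesssim\eps m,
\end{equation}
and with the following property. If $U$ satisfies $\E\Var(u(E)|U)\lesssim\eps$ and $\I(U;E)\lesssim dt$, then for some power of two $2\le n'\le\exp(O(\lambda^{14}))$,
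\begin{equation}\label{contract}
D(n'E)\le\frac9{10}D(E)+\frac{\log2}{10t}\,\I(U;E)+O(d/\lambda).
\end{equation}
\end{proposition}

The variable $O$ of Lemma \ref{circuit} is a noisy measurement of the root, and it carries little information compared with the number of leaves. On most leaves its effect is therefore small, and is described by additive functions. We choose a half-circuit that avoids the other leaves. Once $U$ is known, many measurements then say little about the root, and this forces slow growth.

Throughout this section $\mu$ is the law of $E$, and
\[k_1=\eps^{-200},\qquad k_2=\eps^{-4},\qquad k=\eps^{-9}k_1,\qquad b=\eps^{-10}.\]
By Lemma \ref{stable}(i), $D(2^aE)\le(1+O(\eta t))D(E)$ whenever $a\lesssim t$.

\subsection{The Effect of One Measurement}
Let $E_{j,a}$, for $j\le N$ and $a\le k$, be independent copies of $E$, and call $\mathbf E_a=(E_{j,a})_j$ a \emph{column}. Form $O$ from $z=\sum_a\mathbf E_a$. By Lemma \ref{circuit},
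\begin{equation}\label{capacity}
\bbH(O)\le\bbH(kE)+O(p),\qquad\I(O;z)\lesssim p.
\end{equation}
We first condition on some columns to make the others nearly independent, as in correlation rounding \cite{RT}. The numbers $\iota_a=\I(O;\mathbf E_{a+1}|\mathbf E_{\le a})$ are nondecreasing and have sum $O(p)$. By averaging, there is $1\le h\le k/4$ such that $\iota_{h+q}-\iota_{h-1}\lesssim qp/k^2$ for both $q=m$ and $q=k_1k_2$. Write $\cP=\mathbf E_{\le h}$.

Given $(O,\cP)$, all the later entries at leaf $j$ have the same law $f_j\mu$. Let $\kappa_j=\KL(f_j\mu\|\mu)$. Then
\begin{equation}\label{kappa}
\iota_{h-1}\le\sum_j\E\kappa_j\le\iota_h\lesssim p/k.
\end{equation}
For the first inequality, expand $\iota_{h-1}$ over the leaves by the chain rule. In the $j$th term, exchange $E_{j,h}$ with $E_{j,h+1}$ and then condition on the rest of column $h$. It follows that, for our two values of $q$,
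\begin{equation}\label{product}
\E\,\KL\Bigl(\mathbf E_{h+1},\dots,\mathbf E_{h+q}\bigm|O,\cP\Bigm\|\bigotimes_j(f_j\mu)^{\otimes q}\Bigr)\lesssim q^2p/k^2.
\end{equation}

Let $F_j$ be the conditional density of $m$ entries at leaf $j$ with respect to $\mu^{\otimes m}$. It is a function of their sum. Let $\tau_j$ be the divergence of their conditional law from $(f_j\mu)^{\otimes m}$, so that $\sum_j\E\tau_j\lesssim\eps^{100}p/k$. Call $j$ \emph{quiet} if $\kappa_j\le\eps^{60}$. For quiet $j$ we have, in $L^2(\mu^{\otimes m})$,
\begin{equation}\label{expand}
\sqrt{F_j}=\prod_{a\le m}\sqrt{f_j(E_a)}+O(\sqrt{\tau_j})=\mathrm{const}+\alpha^{m-1}\sum_{a\le m}\sqrt{f_j(E_a)}+O(\sqrt{\tau_j}+m\kappa_j),
\end{equation}
where $\alpha=\E_\mu\sqrt{f_j}\ge1-\kappa_j/2$.

Let $\bar f_j$ be $f_j$ clipped to the interval $[1/2,2]$, and put $\pi_j=\E_\mu(1+f_j)\one[f_j\ne\bar f_j]$. Then $\pi_j\lesssim\kappa_j$. Let $\pi_j'$ be the part of $\pi_j$ on which $\log f_j\le\eps^{-23}$, so that $\pi_j-\pi_j'\lesssim\eps^{23}\kappa_j$. We claim that
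\begin{equation}\label{moderate}
\pi_j'\lesssim\tau_j+\exp(-\eps^{-24})\qquad\text{for quiet }j.
\end{equation}
We may assume that $\tau_j$ is below a small constant. Then $\phi=\one[|\sqrt{F_j}-1|>1/10]$ has mean at most $1/8$ under $\mu^{\otimes m}$. By Lemma \ref{stable}(iii), $\E[\phi|E_1]\le1/4$ outside a set of measure $6e^{-\sqrt m/32}$, which accounts for the second term in \eqref{moderate}. Fix any other value of $E_1$ at which $f_j\ne\bar f_j$. With conditional probability at least $1/2$, both $\sqrt{F_j}$ and $\prod_{a\ge2}\sqrt{f_j(E_a)}$ lie in $[0.9,1.1]$. The squared error in the first equality of \eqref{expand} is then $\gtrsim1+f_j(E_1)$. This proves \eqref{moderate}.

Define $u$ to have one coordinate
\[\bigl(\P(O,\cP)\,k/p\bigr)^{1/2}\bigl(\bar f_j^{1/2}-1\bigr)\]
for each value of $(O,\cP)$ and each quiet $j$. The first two parts of \eqref{uprops} follow from \eqref{kappa} and the bound on $N$. By \eqref{expand} and \eqref{moderate}, the conditional variance in the third is
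\[\lesssim\frac kp\,\E\sum_{j\text{ quiet}}(\tau_j+m^2\kappa_j^2+m\pi_j)\lesssim\eps m.\]

Now fix $U$ as in the proposition. Taking expectations under the joint law of $(E,U)$, put
\[g_j(U)=\frac{\E[\bar f_j|U]}{\E\bar f_j},\qquad\chi_j=\log\frac{\bar f_j(E)}{g_j(U)},\qquad r_j=\max\bigl(0,\log\E[f_je^{\chi_j}]\bigr).\]
Since $\E[\bar f_j^2/g_j]=\E[(\bar f_j-g_j)^2/g_j]+2\E\bar f_j-1$, we have
\[r_j\lesssim\E\Var(\bar f_j^{1/2}|U)+\pi_j\lesssim\kappa_j.\]
Define the \emph{weight} of an entry at leaf $j$ by
\[\omega_j=\begin{cases}(\log f_j)\one[\log f_j>\eps^{-23}]&\text{if $j$ is quiet,}\\ \kappa_j+(\log f_j)\one[f_j>2]&\text{otherwise.}\end{cases}\]
Its mean under $f_j\mu$ is $O(\kappa_j)$. The hypothesis on $U$ and \eqref{moderate} give
\begin{equation}\label{residual}
r_j+(\log f_j)\one[f_j>2]\lesssim\omega_j+e_j,\qquad\text{where }e_j\ge0\text{ and }\sum_j\E\,e_j(E_{j,h+1})\lesssim\eps p/k.
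\end{equation}

\subsection{Avoiding the Heavy Leaves}
Call the $k_1k_2$ columns after $\cP$ the \emph{block}, and the first $k_1$ of them the \emph{test columns}. Let $x\in G^N$ be the sum of the block and $y\in G^N$ the sum of the test columns. Let $O_1,\dots,O_b$ be conditionally independent copies of $O$ given $\cP$ and the block, with weights $\omega_j^{(i)}$. Write $\cX$ for the collection consisting of $\cP$, the block and the $O_i$.

We need a half-circuit that carries little weight. It must also be \emph{exactly} independent of the test columns, so that Lemma \ref{circuit} applies to it.

\begin{lemma}\label{avoid}
There are a random half-circuit $\sigma$, independent of the test columns, and an event $\cG$ determined by $\cX$, such that $\P(\cG)\ge1-d^{-8}$, $\I(\sigma;\cX)\lesssim\eps^{10}p$, and
\[\E\,\one_{\cG}\sum_{j\in\sigma}\sum_{i\le b}\sum_{a\text{ test}}\omega_j^{(i)}(E_{j,a})\lesssim p.\]
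\end{lemma}
\begin{proof}
For a vertex $v$, let $\Omega_{v,a}$ be the sum of $\min(\omega_j^{(i)}(E_{j,a}),d^{10})$ over all $i$ and all leaves $j$ below $v$. Put
\[\Omega_v=\sum_{a\text{ test}}\Omega_{v,a},\qquad\bar\Omega_v=\E[\Omega_v|\cP,x,O_{\le b}].\]
Call a vertex $v$ of height $s$ \emph{heavy} if $\bar\Omega_v\ge\eps^{-12}L^s$, and \emph{light} otherwise. Let $\cG$ be the event that the root is light and no weight of a test entry exceeds $d^{10}$. The expected total weight is $O(bk_1p/k)=O(p/\eps)$, so Markov's inequality gives the bound on $\P(\cG)$.

\emph{Light leaves.} A light leaf is quiet for every $i$, since $k_1\eps^{60}>\eps^{-12}$. Let $F_{ij}$ be the density of the block entries at leaf $j$ given $(O_i,\cP)$. It is a function of $x_j$. By \eqref{capacity},
\[\sum_j\P\bigl(\log F_{ij}>\tfrac12\eps^{-23}\bigr)\lesssim\eps^{23}p.\]
So the light leaves at which this happens for some $i$ have expected weight $\lesssim b\eps^{-12}\eps^{23}p\le p$. At the other light leaves, $F_{ij}\le\exp(-\frac12\eps^{-23})f_j^{(i)}$ wherever $\omega_j^{(i)}\ne0$. Their expected weight is therefore $\lesssim\exp(-\frac12\eps^{-23})p/\eps\le p$.

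\emph{Construction of $\sigma$.} Call a vertex \emph{flagged} if it is heavy and its parent is light. On $\cG$, every heavy leaf is flagged or has a flagged ancestor. A flagged vertex of height $s$ has $\bar\Omega_v<\eps^{-12}L^{s+1}$, and each group contains fewer than $L$ flagged vertices. The expected number of flagged vertices of height $s$ is $O(N_s)$, where $N_s=\eps^{11}p/L^s$. Hence the set $\Phi_s$ of flagged vertices of height at least $s$ has
\[\bbH(\Phi_s)\lesssim N_s\ell .\]
This set depends on the block only through $x$. Splitting the block into $k_2$ equal parts gives $\I(\Phi_s;y)\le\bbH(\Phi_s)/k_2$.

In each group $\gamma$, choose a uniformly random half $W'_\gamma$ among the halves containing its flagged vertices. Permutations of the subtrees within groups preserve the law of the whole construction, and they act transitively on systems of halves. So $W'$ is uniformly distributed.

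We make $W'$ independent of $y$ by Marton's coupling \cite{Mar}. Order the groups from the top of the tree downwards. Let $Q_\gamma$ be the law of $W'_\gamma$ given $y$ and the earlier coordinates of $W'$, and let $P_\gamma$ be the uniform law. Put
\[\theta_\gamma=\bigl(1-P_\gamma(W'_\gamma)/Q_\gamma(W'_\gamma)\bigr)_+.\]
With probability $1-\theta_\gamma$ let $W_\gamma=W'_\gamma$. Otherwise draw $W_\gamma$ from the normalization of $(P_\gamma-Q_\gamma)_+$. Then $W$ is uniform and independent of $y$. Let $\sigma$ be obtained by deleting the halves $W_\gamma$. Given $y$, the test columns are independent of $W$, so $\sigma$ is independent of the test columns. Moreover
\[\I(\sigma;\cX)\le\I(W;\Phi_0|y)\le\bbH(\Phi_0)\lesssim\eps^{10}p.\]
Since $\E\theta_\gamma^2\le4\,\E\,\KL(Q_\gamma\|P_\gamma)$, the sum of $\E\theta_\gamma^2$ over the groups of height-$s$ vertices is $\lesssim N_s\ell/k_2$. Write $\theta_v$ for $\theta_\gamma$ when $v\in\gamma$. By Cauchy--Schwarz,
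\begin{equation}\label{uncovered}
\sum_{v\text{ of height }s}\E\,\theta_v\one[v\text{ flagged}]\lesssim N_s\sqrt{L\ell/k_2}.
\end{equation}

\emph{The surviving flagged vertices.} It remains to bound $\sum_v\E\,\Omega_v\theta_v\one[v\text{ flagged}]$. Here $\Omega_v$ and $\theta_v$ may be correlated, and we use Lemma \ref{pivot} to separate them.

Fix $v$ of height $s$. Let $\P_1$ be the law conditioned on $v$ being flagged. Let $\P_2$ have density $k_1\Omega_{v,h+1}/\bar\Omega_v\le d^{O(1)}$ with respect to $\P_1$. By symmetry among the test columns,
\begin{equation}\label{tilt}
\E\,\Omega_v\theta_v\one[v\text{ flagged}]\le\eps^{-12}L^{s+1}\,\P(v\text{ flagged})\,\E_2\theta_v .
\end{equation}
A subscript $v$ or $-v$ will denote restriction to the leaves below $v$ or to the other leaves. Let $\Xi$ consist of $y_{-v}$ and the part of $W'$ at heights at least $s$. Then $\theta_v$ is a function of $(\Xi,y_v)$. Given $(\cP,x,O_{\le b})$, the block entries below $v$ are independent of $\Xi$ and the density of $\P_2$ has mean one. So $(\Xi,x_v)$ has the same law under $\P_1$ and $\P_2$.

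Let $\delta_v$ be the mean divergence under $\P_1$ of $(\mathrm{block}_v|\Xi)$ from the product law. The corresponding density is a function of $(\Xi,x_v)$, so under $\P_2$ the mean divergence is at most $\delta_v+O(\ell)$. Apply Lemma \ref{pivot} to the tuple of entries below $v$, under each of the two measures. This gives
\begin{equation}\label{compare}
\E_2\theta_v\le\E_1\theta_v+O\bigl(\sqrt{(\delta_v+\ell)/k_2}\bigr).
\end{equation}
Furthermore,
\[\P(v\text{ flagged})\,\delta_v\le\I(\Phi_s;y_v|y_{-v})+\I(\Phi_s;\mathrm{block}_v|y)\le2\,\I(\Phi_s;\mathrm{block}_v|y).\]
For the last step, exchange the test entries below $v$ with $k_1$ other columns of $\mathrm{block}_v$, and then condition on $y_v$. The variables $\mathrm{block}_v$ of height $s$ are independent given $y$, so the right side sums to at most $2\bbH(\Phi_s)\lesssim N_s\ell$.

Combine this with \eqref{uncovered}, \eqref{tilt}, \eqref{compare} and Cauchy--Schwarz. Height $s$ then contributes
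\[\lesssim\eps^{-12}L^{s+1}N_s\sqrt{L\ell/k_2}=\eps pL^{3/2}\ell^{1/2}\le p/J.\qedhere\]
\end{proof}

\subsection{Many Measurements}
Put $X_*=n_1k_1E$. Let $R$ consist of $\cP$ and the block columns that are not test columns, and let $\cM=(R,\Lambda(y))$. By the definition of $O$,
\[O_i=\rho(y)+\nu_i,\]
where, given $\cM$, the $\nu_i$ are independent copies of a variable $\nu$ and are independent of $y$.

By (A1) and Lemma \ref{circuit}, $c(X_*;O)\le c(X_*;-kE)+c(kE;\cC(kE))\lesssim d$. Hence
\begin{equation}\label{noise}
\bbH(O+2X_*)\le\bbH(kE)+O(p).
\end{equation}
Lemma \ref{circuit} also gives $c(\rho(y)|\cM;X_*)\lesssim d$.

A truncation is needed to deal with the complement of $\cG$. For $S=\rho(y)$ or $S=\nu$, call a value $s$ \emph{remote} if
\[\KL\bigl(s+X_*\,\|\,(S|\cM)+X_*\bigr)>d^4.\]
The mean of this divergence is $c(S|\cM;X_*)\le d^2$, so remote values have probability at most $d^{-2}$. Let $\cE$ be the event that $\rho(y)$ is not remote. Let $\tilde O_i$ be a blank symbol if $\nu_i$ is remote, and otherwise $O_i$ plus a fresh copy of $2X_*$.

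Independently for each test entry, draw $U$ from its conditional law given that entry, and call the resulting array $\mathbf U$. Let $\mathcal K$ consist of $\mathbf U$ and the test entries outside $\sigma$. Let $B$ consist of $\sigma$, $\one_\cG$, $\one_\cE$ and the set of blanks. A subscript $B$ denotes conditioning on its value. By Lemma \ref{avoid}, the law of $(\cX,\mathbf U)$ satisfies
\begin{equation}\label{Bsmall}
\E\,\KL(\P_B\|\P)\lesssim\eps^{10}p .
\end{equation}

\begin{lemma}\label{little}
$\E\,\one_\cG\,\I_B(\text{test columns};R,O_{\le b}\,|\,\mathcal K)\lesssim p$.
\end{lemma}
\begin{proof}
Under $\P$, the variable $R$ is independent of the test columns and $\mathbf U$, and the $O_i$ are independent given all of these. So the information in question is at most
\[2\KL(\P_B\|\P)+\sum_i\I_B(\text{test columns};O_i|R,\mathcal K).\]
Fix $i$. Let $\Delta_B$ be the mean divergence under $\P_B$ of $(\mathrm{block},\mathbf U\,|\,O_i,\cP)$ from the law in which the entries are independent with laws $f_j\mu$. By \eqref{product} and \eqref{Bsmall}, $\E\Delta_B\lesssim\eps^{10}p$.

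In what follows, sums run over the test entries in $\sigma$. Condition on $O_i$, on $R$, and on the test entries and the part of $\mathbf U$ outside $\sigma$. The $i$th term above is at most the divergence of the remaining pairs $(E,U)$ from their original product law, minus the same divergence for their $U$-components. The former is at most $\Delta_B+\E_B\sum\log f_j$. The latter is at least $\E_B\sum\log g_j$, because $g_j$ is a density. Also $\E_B\sum\chi_j\le\Delta_B+\E_B\sum r_j$ by (A4). So the $i$th term is at most
\[2\Delta_B+\E_B\sum\bigl(r_j+(\log f_j)\one[f_j>2]\bigr).\]
Sum over $i$, and use \eqref{residual} and Lemma \ref{avoid}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $F=k_1(E|U)$. By Lemma \ref{stable}(ii),
\begin{equation}\label{HF}
\bbH(F)\ge\bbH(k_1E)-\I(U;E)-O(p).
\end{equation}
We follow the nonnegative quantity $c(X_*;\Theta)$ as $\Theta$ runs through conditional laws of $\rho(y)$. On average, further conditioning increases it, but by no more than the information gained about $\rho(y)$.

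First condition on $(\sigma,\mathcal K,\Lambda(y))$. The leaves of $\sigma$ carry independent copies of $F$, so Lemma \ref{circuit} for half-circuits gives $\bbH(\Theta)\ge\bbH(F)-O(d)$ on average. Also $\bbH(\Theta+X_*)\le\bbH(X_*)+O(d)$ on average. Revealing the rest of $B$ costs at most $b+2$. Now restrict to $\cE$ and reveal $R$ and the $\tilde O_i$. On $\cG$ this costs $O(p)$, by Lemma \ref{little}. On $\cE\setminus\cG$ it costs at most $\KL(\P_B\|\P)+2bd^4$, by the definition of remoteness, and this contributes $O(p)$ to the mean.

From now on let $\Theta$ be the law of $\rho(y)$ given $\cE$ and a value of $(\cM,\tilde O_{\le b})$. This is a coarser conditioning than the last one, so
\begin{equation}\label{large}
\E\,\one_\cE\,c(X_*;\Theta)\le\bbH(X_*)-\bbH(F)+O(p)\lesssim dt.
\end{equation}
As $\bbH(\Theta)\ge\bbH(X_*)-c(X_*;\Theta)$, on $\cE$ the $b$ measurements $\tilde O_i$ carry information $O(dt)$ about $\rho(y)$ given $\cM$. Their successive contributions decrease, so one more would carry $O(dt/b)$. Given $\cM$, let $q$ be the probability that $\nu$ is not remote, and let $\tilde\nu$ be $\nu$ conditioned on this event, plus $2X_*$. We have shown the first of the bounds
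\[\E\,\one_\cE\,q\,c(\Theta;\tilde\nu)\lesssim dt/b,\qquad\E\,\one_\cE\,q\,\bigl(\bbH(\tilde\nu)-\bbH(X_*)\bigr)\le\bbH(O+2X_*)-\bbH(X_*),\]
and the second follows from concavity of entropy.

Let $\E'$ denote expectation with weight proportional to $\one_\cE q$. This weight has mean at least $1-2d^{-2}$. Take a power of two $j$ of order $b/t$. For each fixed law $\Theta$ we have $\bbH(j\Theta)\le\bbH(\tilde\nu)+j\,c(\Theta;\tilde\nu)$. By \eqref{noise} and \eqref{large},
\[\E'\bbH(j\Theta)\le\bbH(kE)+O(p),\qquad\E'\bbH(\Theta)\ge\bbH(F)-O(p).\]
Let $X=2^i\Theta$, with $i$ uniform subject to $1\le2^i<j$. We have $\log j=10t-O(\log t)$ and
\[\bbH(kE)-\bbH(k_1E)\le\frac{9t}{\log2}D(E)+O(p).\]
Telescoping and using \eqref{HF}, we find that $\E'D(X)$ is bounded by the right side of \eqref{contract}.

It remains to transfer this bound to a sum of copies of $E$. Put $c_a=c(2^ak_1E;X)$. By Lemma \ref{stable}(i),
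\[c_{a+1}-c_a\le D(X+2^ak_1E)\le D(X)+\eta c_a,\]
and $c_0\le c(X_*;\Theta)$. For $a=\lceil\lambda^{14}\rceil$ we obtain
\[\bbH(2^ak_1E)\le\E'\bigl[\bbH(X)+c_a\bigr]\le\bbH(k_1E)+O(dt)+(1+O(1/\lambda))\,a\,\E'D(X).\]
One of the $a$ doublings from $k_1E$ to $2^ak_1E$ therefore satisfies \eqref{contract}.
\end{proof}

\section{Counting Dimensions}\label{sec:dim}
We now construct a cheap variable $U$ when $E$ is a long sum. For a function $w$, write $w_q=w(Y_1)+\dots+w(Y_q)$. Put $K_0=\eps^{-100}$.

\begin{proposition}\label{dim}
Let $Y$ be stable, and let $n$ be a power of two with $\exp(10\lambda^{14})\le n\le d^{20}$. Suppose that $D(Y),D(nY)\le20d$. Then there are an integer $r\ge0$ and a power of two $2\le n'\le\exp(O(\lambda^{14}))$ with
\[\tfrac r2\log2\le D(Y)+O(d/\lambda),\qquad D(n'nY)\le\tfrac9{10}D(nY)+\tfrac1{10}\cdot\tfrac r2\log2+O(d/\lambda).\]
Moreover there is an $\R^r$-valued function $w$ with $\E w(Y)=0$ and $\E|w(Y)|^2\le de^{O(t)}$ such that, for $1\le q\le n$,
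\begin{equation}\label{wprops}
\E\Var(w_q|qY)\le de^{O(t)}q^2/n,\qquad\h(w_{q^2}+K_0\sqrt q\,Z)\ge r\log q-O((r+d)t).
\end{equation}
\end{proposition}
\begin{proof}
Apply Proposition \ref{key} to $E=nY$, and center $u$. Put
\[g=\E\Bigl[\sum_{a\le m}u(E_a)\Bigm|mE\Bigr],\qquad v(Y_1)=\sqrt n\,\E[g|Y_1],\qquad V=n^{-1/2}\sum_{a\le n}v(Y_a).\]
By \eqref{uprops} and (A5), both $u(E_1)$ and $V$ are within $O(\sqrt\eps)$ of $\E[g|E_1]$ in $L^2$.

\emph{Tails.} We claim that, for a large constant $C$,
\begin{equation}\label{tails}
\E|u|^2\one[|u|>C\sqrt m]\lesssim\eps .
\end{equation}
The indicator $\phi=\one[|g|>C\sqrt m/2]$ has mean at most $1/8$. By Lemma \ref{stable}(iii) and the bound $|u|\le d^{O(1)}$, we may ignore the values of $E_1$ with $\E[\phi|E_1]>1/4$. Fix any other value with $|u(E_1)|>C\sqrt m$. With conditional probability at least $1/2$ we have $\phi=0$, no other $|u(E_a)|$ exceeds $C\sqrt m$, and $|\sum_{a\ge2}u(E_a)|\le C\sqrt m/4$. In that case $|\sum_au(E_a)-g|\ge|u(E_1)|/4$. The corresponding events for the $m$ summands are disjoint, so \eqref{uprops} gives \eqref{tails}.

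\emph{The function $w$.} Let $P$ be a standard Gaussian matrix with $R=\lceil d\eps^{-60}\rceil$ rows, conditioned on the event $\E[|Pg|^2\,|\,P]\le2R\,\E|g|^2$. This event has probability at least $1/2$. Fix $P$ for the moment, and put
\[\tilde w=Pv,\qquad\Gamma=\E\Cov(\tilde w|\tilde w+K_0Z).\]
Let $r$ be the number of eigenvalues of $\Gamma$ exceeding $\eps$, and let $w$ be the projection of $\tilde w$ onto their eigenspaces. The variance bound and the first part of \eqref{wprops} follow from (A5).

For the second part, split $q^2$ summands into $q$ batches of size $q$, and give the $l$th batch a standard Gaussian $Z_l$. Let $S=\tilde w_{q^2}+K_0\sum_lZ_l$, and let $\psi(s)=\E[\tilde w|\tilde w+K_0Z=s]$. If $Y_a$ is in batch $l$, then $S$ is the sum of $\tilde w(Y_a)+K_0Z_l$ and an independent variable. Hence
\[\E[\tilde w_{q^2}|S]=\E\Bigl[\sum_a\psi\bigl(\tilde w(Y_a)+K_0Z_{l(a)}\bigr)\Bigm|S\Bigr].\]
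Replace each term on the right by its mean given $Z_{l(a)}$. By orthogonality this costs $O(q\sqrt R)$ in $L^2$. We may then condition on $\sum_lZ_l$, through which alone $S$ depends on the $Z_l$. By (A5) the result is $qM\sum_lZ_l+O(q\sqrt R)$, where
\[M=\E\,\psi(\tilde w+K_0Z)Z^{\mathsf T}=\Gamma/K_0.\]
The score of $S$ is $\varsigma=-\E[\sum_lZ_l|S]/(K_0q)$. Thus $\E[\tilde w_{q^2}|S]=-q^2\Gamma\varsigma+O(q\sqrt R)$, and so $\E|\Gamma\varsigma|^2\lesssim R/q^2$. The projection of $S$ to $\R^r$ therefore has Fisher information $O(R/(\eps q)^2)$, and (B5) gives \eqref{wprops}.

\emph{The bound on $r$.} Take a power of two $q$ with $\log q=\lambda^{14}+O(1)$. By data processing and \eqref{wprops},
\begin{align*}
\bbH(q^2Y)-\bbH(qY)&\ge\h(w_{q^2}+K_0\sqrt q\,Z)-\h(w_q+K_0\sqrt q\,Z)-\frac{\E\Var(w_{q^2}|q^2Y)}{2K_0^2q}\\
&\ge\tfrac r2\log q-O((r+d)t).
\end{align*}
By Lemma \ref{stable}(i), the left side is at most $(1+O(1/\lambda))D(Y)\log q/\log2$. This gives the stated bound on $r$. From now on $r$ is the largest value that occurs as $P$ varies, and $w$ is a corresponding function.

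\emph{The variable $U$.} Let $P$ be random again, put $\sigma^2=\eps R/d$, and set
\[U=\bigl(P,\ (\tilde w(Y_a)+K_0Z_a)_{a\le n},\ PV+\sigma Z\bigr).\]
By Lemma \ref{stable}(ii) and the Gaussian entropy bound,
\[\I(U;E)\le n^{2\eta}O(R/K_0^2)+\tfrac12\E\log\det(I+\Gamma/\sigma^2)\le\tfrac r2t+O(d).\]
Here we used $\tr\Gamma\lesssim R$ and $n^{2\eta}\le1/\eps$. Linear estimation gives $\E\Var(PV|U)\le r\sigma^2+\eps R\lesssim\eps R$, so also $\E\Var(Pu(E)|U)\lesssim\eps R$.

We remove $P$ by a Johnson--Lindenstrauss argument. Let $E'$ be a conditionally independent copy of $E$ given $U$. Each of $E,E'$ is independent of $P$, so
\[\I(P;E,E')\le\I(E;E'|P)\lesssim dt.\]
For a fixed vector $\xi$, the event $|P\xi|^2<R|\xi|^2/4$ has probability $e^{-\Omega(R)}$. By (A4), it has probability $O(dt/R)$ for $\xi=u(E)-u(E')$. Together with \eqref{tails}, this gives
\[\E|u(E)-u(E')|^2\lesssim\eps+mdt/R\lesssim\eps.\]
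So $U$ is admissible in Proposition \ref{key}, and \eqref{contract} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
By Lemma \ref{stable}(i), multiplying $n$ by a power of two that is at most $\exp(O(\lambda^{14}))$ multiplies $D(nY)$ by at most $1+O(1/\lambda)$. Start with the least power of two $n\ge\exp(10\lambda^{14})$ and apply Proposition \ref{dim} repeatedly. At each step
\[D(n'nY)-D(Y)\le\tfrac9{10}\bigl(D(nY)-D(Y)\bigr)+O(d/\lambda).\]
So the excess stays $O(d/\lambda)$ along the resulting sequence, and hence between its terms.
\end{proof}

\section{Constructing the Lift}\label{sec:lift}
We work with variables $T=(X,V)$ in $G\times\R^r$, where $r\lesssim d$, $X$ is finitely supported and $\E|V|^2<\infty$. When $T$ has a density, $\bbH$ and $D$ refer to the product of counting and Lebesgue measure. For an invertible matrix or a positive scalar $B$, put
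\[\bbH_B(T)=\I(T;T+BZ)=\bbH(T+BZ)-\h(BZ).\]
This is the entropy of $T$ at resolution $B$. Let $\d_B[T;T']$ be the Ruzsa distance between the rounded variables $(X,\lfloor B^{-1}V\rfloor)$ and $(X',\lfloor B^{-1}V'\rfloor)$. We call $B'$ \emph{coarser} than $B$ if $B'B'^{\mathsf T}\succeq BB^{\mathsf T}$.

\begin{lemma}\label{clean}
Suppose that $D_0=D(T+BZ)\le5d$. There is a finitely supported $T'$ with the following properties, for every $B'$ coarser than $B$ and every power of two $n\le d^{20}$:
\begin{gather*}
\d_{B'}[T;T']\lesssim d/\eta,\qquad D(T'+B'Z)\le D_0+O(\eta d),\\
\bbH(n(T'+B'Z))-\bbH(T'+B'Z)\le(D_0+O(d/\lambda))\log n/\log2 .
\end{gather*}
\end{lemma}
\begin{proof}
We may assume $B=I$. Let $Y_0$ be $T+Z$ rounded to the lattice $\zeta\Z^r$ and restricted to a ball whose probability tends to one as $\zeta\to0$. Spreading $Y_0$ over the lattice cells gives variables with bounded densities and second moments that converge to $T+Z$ in total variation. Hence
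\[\bbH(Y_0)=\bbH(T+Z)-r\log\zeta+o(1),\qquad D(Y_0)\le D_0+o(1).\]
Let $T'$ be the stable variable that Lemma \ref{exist} provides for $Y_0$. The distance bound follows from (B1), which also gives $\bbH(T'+Z)-\bbH(T'+\zeta Z)\lesssim d/\eta$ uniformly in $\zeta$. So for some $\sigma\in[\zeta,1/2]$ we have $c(\sigma Z;T'+\sigma Z)=o(1)$. By (A1),
\[\bbH(n(T'+\sigma Z))-\bbH(T'+\sigma Z)\le\bbH(nT')-\bbH(T')+o(1).\]
By (B3), the same holds with $B'$ in place of $\sigma$. Apply Lemma \ref{exist} and Proposition \ref{growth} to the right side, and take $\zeta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Fix a power of two $q$ with $\log q=\lambda^{18}+O(1)$.

\emph{The initial lift.} Apply Lemma \ref{exist} to $U_A$ to get a stable $Y$ with $D(Y)\le2d$. As long as some power of two $j\le q^{200}$ has $D(jY)\le D(Y)-d/\lambda$, replace $Y$ by $jY$. This happens at most $2\lambda$ times. Now apply Proposition \ref{dim} with $n=q^{100}$. We have $D(n'nY)\ge D(Y)-d/\lambda$, while $D(nY)\le D(Y)+O(d/\lambda)$ by Proposition \ref{growth}. Therefore
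\[\tfrac r2\log2=D(Y)+O(d/\lambda).\]
Put $T_0=(X_0,V_0)=(q^2Y,w_{q^2}/q)$, $\alpha=K_0q^{-1/2}$ and $\beta=q^{-10}$. The variable $X_0$ is a sum of $\exp(O(\lambda^{19}))$ copies of the original stable variable. So Proposition \ref{growth} and \eqref{wprops} give
\begin{gather*}
\d[X_0;U_A]\lesssim d\lambda^{19},\qquad-O(dt)\le\h(V_0+\alpha Z)\le\h(V_0+Z)\le O(dt),\\
\bbH_\beta(T_0)\le\bbH(X_0)+O(d),\qquad D(T_0+\beta Z)\le r\log2+O(d/\lambda).
\end{gather*}

\emph{The invariants.} For $s\lesssim\lambda^2$ we construct $T_s$ and $B_s$, starting from $B_0=\beta I$, such that $\|B_s\|\le\beta$ and
\begin{equation}\label{invariants}
\begin{gathered}
D(T_s+B_sZ)\le D(T_0+\beta Z)+O(s\eta d),\\
\bbH_{B_s}(T_s)\le\bbH(X_0)+O((s+1)d/\eta),\qquad\d_\alpha[T_s;T_0]\lesssim(s+1)d/\eta .
\end{gathered}
\end{equation}
Given $T_s$ and $B=B_s$, let $T'=(X',V')$ come from Lemma \ref{clean}. For powers of two $n\le d^{20}$ we get
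\begin{equation}\label{upper}
\bbH_{\sqrt nB}(nT')\le\bbH(X_0)+\bigl(\tfrac r2+O(d/\lambda)\bigr)\log n+O(d\lambda^{17}).
\end{equation}
By (B1), both $\h(V'+\alpha Z)$ and $\h(V'+Z)$ are $O(d\lambda^{17})$ in absolute value. So (B4) applies at some $\sigma\in[\alpha,1]$ with $\theta\lesssim d/\lambda$. Data processing gives $\bbH_1(nT')-\bbH_1(T')\ge\bbH_1(nV')-\bbH_1(V')$. Hence
\begin{equation}\label{lower}
\min\bigl(\bbH_1(nV'),\ \bbH_1(nT')-\bbH(X_0)\bigr)\ge\bigl(\tfrac r2-O(d/\lambda)\bigr)\log n-O(d\lambda^{17}).
\end{equation}

\emph{Improving the resolution.} Take $n=q$ in these bounds. They show that $\bbH_{\sigma B}(qT')$ drops by only $O(d\lambda^{17})$ as $\sigma$ runs from $q^{1/2}$ to $q^{5/8}$. Change coordinates so that $B=I$. By (B5), there is $\tau\in[1,q^{1/8}]$ for which
\[g=\E[Z\,|\,qT'+\tau\sqrt q\,Z]\quad\text{satisfies}\quad\E|Z-g|^2\lesssim d/\lambda.\]
Put $M=\E gZ^{\mathsf T}=\E gg^{\mathsf T}$, so that $0\preceq M\preceq I$ and $\tr(I-M)\lesssim d/\lambda$. Let $\Pi$ project onto the eigenspaces of $M$ with eigenvalue at least $1/2$. Then $\Pi^\perp$ has rank $O(d/\lambda)$.

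Write $\sqrt q\,Z=Z_1+\dots+Z_q$. Split each $\tau Z_a$ into two independent Gaussians, the first of which, $N_a$, has covariance $\tau^2\Pi+\Pi^\perp$. Then $\Pi N_a=\tau\Pi Z_a$. Define
\[S_a=T'_a+N_a,\qquad\psi(S_1)=\tau\sqrt q\,M^{-1}\Pi\,\E[g|S_1].\]
By (A5), up to errors with second moment $O(\tau^2r/q)$,
\begin{enumerate}
\item[(a)] $\psi(S_1)+\psi(S_2)$ is a function of $S_1+S_2$;
\item[(b)] $\psi(S_1)-\Pi N_1$ is a function of $T'_1$.
\end{enumerate}
Set
\[T_{s+1}=S_1-\psi(S_1),\qquad B_{s+1}=q^{-1/8}\Pi+\Pi^\perp.\]
By (a), the pair $(S_1,B_{s+1}Z-\psi(S_1))$ has doubling at most $D(S_1)+\frac r2\log2+O(r/\sqrt q)$. Adding its second component to its first is a shear, so (B3) gives
\[D(T_{s+1}+B_{s+1}Z)\le D(S_1)+O(r/\sqrt q)\le D(T_s+B_sZ)+O(\eta d).\]
By (b), $T_{s+1}$ is a function of $T'_1$ plus a vector $e$ with $\E|B_{s+1}^{-1}e|^2\lesssim r$. Hence
\[\bbH_{B_{s+1}}(T_{s+1})\le\I(T'_1;S_1)+O(r)\le\bbH_{B_s}(T_s)+O(d/\eta).\]
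In the original coordinates, $T_{s+1}-T'_1$ has second moment $\lesssim\beta^2\tau^2r\le\alpha^2r$. With (B1), this proves \eqref{invariants} for $s+1$.

\emph{Conclusion.} Stop at the first $s$ with $q^{s/16}\ge d^{10}$, so that $s\lesssim\lambda^2$. The singular values of $B_s/\beta$ lie in $[q^{-s/8},1]$, and their product is at most $q^{-s(r-O(d/\lambda))/8}$. So only $O(d/\lambda)$ of them exceed $d^{-10}$. Let $T=T'$ at this last stage, and let $n\in[d^{10},2d^{10}]$ be a power of two. By (B2),
\[\bbH_1(nT)\le\bbH_{\sqrt nB_s}(nT)+O(d\ell/\lambda).\]
Since $d\ell/\lambda=d\lambda^{19}$, the proposition follows from \eqref{invariants}, \eqref{upper}, \eqref{lower} and (B1).
\end{proof}

\section{Structure from the Lift}
The passage from slow growth to a Bohr set follows \cite[Section 4]{Ra} and \cite{S2}.

\begin{proof}[Proof of Proposition \ref{structure}]
Round $V$ to the lattice $n^{-1}\Z^r$. This changes the hypotheses by $O(r)$, and lets us work in the discrete group $G'=G\times n^{-1}\Z^r$. Let $\pi:G'\to G$ be the projection. Let $C$ be the set of lattice points in $[0,1)^r$, and put $N=nT+U_{A\times C}$, with second component $V_N$. The hypotheses and (A1), (A2) give
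\begin{gather}
c(-T;U_{A\times C})\lesssim\Delta,\qquad\d[X;U_A]\lesssim\Delta,\qquad\bbH(nT)-\bbH(T)\lesssim d\ell,\notag\\
\bbH(N)\le\bbH(nT+U_C)+c(U_A;T+U_C)\le\bbH(V_N)+\log|A|+O(\Delta).\label{fibre}
\end{gather}

Let $j=\lceil d^8\rceil$, and let $\Gamma$ be the set of characters $\chi$ of $G'$ with $|\E\chi(jT)|\ge1/2$. For $\xi\in G'$ write $\theta(\xi)=(\arg\chi(\xi))_{\chi\in\Gamma}\in(-\pi,\pi]^\Gamma$. Define
\[Q(\delta,R)=\{\xi=(x,v)\in G':\|\theta(\xi)\|_\infty\le\delta,\ \|v\|_\infty\le R\}.\]

\emph{Lower bound.} The mean of $\KL(s+jT\|(j+1)T)$ over $s\sim T$ is $c(T;jT)\lesssim\ell/d^7$. By the inequalities of Markov and Pinsker, there is a set $S$ with $\P(T\in S)\ge1/2$ such that $s+jT$ and $s'+jT$ are within $d^{-3}$ in total variation for all $s,s'\in S$. So $\|\theta\|_\infty\le d^{-2}$ on $S-S$.

Let $T_S=(X_S,V_S)$ be $T$ conditioned on $S$. Then $\d[X_S;U_A]$ and $c(-T_S;U_{A\times C})$ are $O(\Delta)$, and so
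\[\bbH(X_S\,|\,U_{A\times C}-T_S)\ge\log|A|-O(\Delta).\]
The intersection of $S$ with some translate of $A\times C$ therefore projects onto a translate of a set $A_0\subseteq A$ with $|A_0|\ge e^{-O(\Delta)}|A|$. Thus
\begin{equation}\label{contains}
A_0-A_0\subseteq\pi Q(d^{-2},1).
\end{equation}

\emph{Upper bound.} Let $\psi$ be the square root of the probability mass function of $N$. We have $c(jT;N)\le j\,c(T;nT)\lesssim\ell/d$. So two translates of $\psi$ by independent copies of $jT$ have mean squared $\ell^2$-distance $O(\ell/d)$. By Plancherel, $|\widehat\psi|^2$ has mass $o(1)$ outside $\Gamma$. Consequently $N+\xi$ is within $o(1)$ of $N$ in total variation for every $\xi\in Q(1/d,2)$.

Let $\xi=(x,v)$ be uniform on a finite set $\mathcal T\subseteq Q(1/d,2)$ for which the sets $x+A$ are disjoint. Coupling $N+\xi$ with a copy of $N$ that is independent of $\xi$ gives $c(\xi;N)\le\log2+\frac12\log|\mathcal T|$. On the other hand,
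\[\bbH(N+\xi)\ge\bbH(V_N)+\bbH(U_A+x\,|\,U_C+v)\ge\bbH(V_N)+\log|A|+\log|\mathcal T|-O(r).\]
By \eqref{fibre}, $|\mathcal T|\le e^{O(\Delta)}$. Taking $\mathcal T$ maximal and using $|A-A|\le K^2|A|$, we get
\begin{equation}\label{size}
|\pi Q(1/d,2)|\le e^{O(\Delta)}|A|.
\end{equation}

\emph{Dimension.} By \eqref{contains} and \eqref{size}, $|Q(1/d,1)|\le e^{O(d\ell)}|Q(d^{-2},1)|$. So there is $\delta\in[d^{-2},1/(4d)]$ such that $Q=Q(\delta,1)$ satisfies
\[|Q+Q|\le|Q(2\delta,2)|\le4^r|Q(4\delta,1)|\le e^{O(d)}|Q|.\]
Let $\tilde G\le G'\times\R^\Gamma$ be generated by $\tilde Q=\{(\xi,\theta(\xi)):\xi\in Q\}$. Let $\varphi$ send $(x,v,\theta)\in\tilde G$ to $(v,\theta)$, and use the norm $\max(\|v\|_\infty,\|\theta\|_\infty/\delta)$. Then $\tilde Q$ is the preimage under $\varphi$ of the unit ball, and the preimage of the ball of radius $2$ injects into $Q(2\delta,2)$. In particular $\ker\varphi$ is finite, and $\varphi(\tilde Q)$ has doubling $e^{O(d)}$ in the free abelian group $\varphi(\tilde G)$.

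By Theorem \ref{weak}, there is $Q_1\subseteq\tilde Q$ of density $e^{-O(d)}$ whose image lies in a coset of a subgroup $L_1\cong\Z^{k}$, with $k\lesssim d$. Our norm induces a seminorm on $L_1\otimes\R$ whose ball of radius $2$ contains finitely many points of $L_1$. By Minkowski's theorem that ball is bounded. Choosing a section of $\varphi$ over $L_1$, we see that the preimage of this ball in $\varphi^{-1}(L_1)$ is a convex coset progression of dimension $k$. It contains $Q_1-Q_1$.

Let $P$ be its projection to $G$. Then $P\subseteq\pi Q(2\delta,2)$, so \eqref{size} bounds $|P|$. By Ruzsa's covering lemma \cite[Lemma 2.14]{TV}, $\tilde Q$ is covered by $e^{O(d)}$ translates of $Q_1-Q_1$, and $A$ is covered by $e^{O(\Delta)}$ translates of $A_0-A_0$. With \eqref{contains}, this covers $A$ by $e^{O(\Delta)}$ translates of $P$.
\end{proof}

\section{Barriers to Improved Bounds}
Our parameters are separated by more than is necessary, and a more careful choice would lower the exponent $19/20$ somewhat. The circuit is a more serious limitation. Its fan-ins decrease geometrically, so its height $J$ is $O(\log n_1)$. To avoid the heavy leaves we need $n_1^J$ to exceed a power of $d$. Together these force $\log n_1\gtrsim\sqrt{\log d}$, and the circuit locates its root only to within entropy $d\log n_1$. So this construction will not give an exponent below $1/2$ in Theorem \ref{main}. A proof of Conjecture \ref{pfr} along these lines would have to find additive functions from sums of boundedly many copies of a variable, and we do not know how to do this.

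\appendix
\section{Entropy and Additive Combinatorics}
The variables in (A1) and (A2) are independent. For (A1)--(A3) see \cite{T,GMT,GGMT}.

\begin{enumerate}
\item[(A1)] Submodularity gives
\[c(Y;X+X')\le c(Y;X)\le c(Y+Y';X)\le c(Y;X)+c(Y';X).\]
It follows that $c(S;X)\le c(S;Y)+c(Y;X)$ and $(n-1)c(Y;nY)\le\bbH(nY)-\bbH(Y)$. Being a mutual information, $c(Y;X)$ is concave in the law of $Y$ and convex in the law of $X$.

\item[(A2)] The distance $\d$ satisfies the triangle inequality, together with
\[|\bbH(X)-\bbH(Y)|\le2\d[X;Y],\qquad\d[X;-Y]\le3\d[X;Y].\]
For any $U$ attached to $X$, we have $\d[X|U;Y]\le\d[X;Y]+\frac12\I(U;X)$.

\item[(A3)] (Fibring lemma.) For a homomorphism $\pi$,
\[\d[X;Y]\ge\d[\pi X;\pi Y]+\d[X|\pi X;Y|\pi Y].\]

\item[(A4)] For probability measures $P,Q$ we have $\E_Q\phi\le\KL(Q\|P)+\log\E_Pe^\phi$. The divergence dominates $\|\sqrt Q-\sqrt P\|_2^2$ and twice the squared total variation distance. It is superadditive over coordinates when $P$ is a product. If $X$ and $Y$ are independent, then $\I(S;X)\le\I(S;X|Y)$.

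\item[(A5)] (Hoeffding decomposition.) Let $X_1,\dots,X_n$ be independent and identically distributed, and let $Z=n^{-1/2}\sum_aZ_a$ with independent standard Gaussians $Z_a$. Let $g(X_1,\dots,X_n,Z)$ be vector-valued, centered and symmetric in the $X_a$. Then for $q\le n$,
\[\E[g\,|\,X_a,Z_a:a\le q]=\sum_{a\le q}\bigl(\E[g|X_a]+n^{-1/2}\E[gZ^{\mathsf T}]Z_a\bigr)+e,\]
where $\E|e|^2\le(q/n)^2\E|g|^2$. Also $\E|\E[g|X_a]|^2\le\E|g|^2/n$. Indeed, the conditional expectation multiplies the squared norm of the component of Hoeffding degree $i$ and Hermite degree $j$ by at most $(q/n)^{i+j}$. Projections of score functions onto additive functions are a known tool in the entropic central limit theorem \cite{JB,MB}.
\end{enumerate}

\section{Gaussian Smoothing}
We use the notation of Section \ref{sec:lift}. The entropy power and isoperimetric inequalities can be found in \cite{DCT}.

\begin{enumerate}
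\item[(B1)] A $\Z^r$-valued variable with second moment $O(r)$ has entropy $O(r)$. Hence $\bbH_B(T)=\bbH(X,\lfloor B^{-1}V\rfloor)+O(r)$. For the same reason, up to a variable of entropy $O(r)$, rounding commutes with addition and is unaffected by a perturbation $e$ with $\E|B^{-1}e|^2\lesssim r$. With (A3), this gives $\d_B\le\d+O(r)$, and $\d_{B'}\le\d_B+O(r)$ for $B'$ coarser than $B$. In particular $\bbH_{B'}(T)$ and $\bbH_{B'}(V)$ change by $O(\d_B[T;T']+r)$ when $T$ is replaced by $T'$.

\item[(B2)] $\bbH_B(T)$ decreases as $B$ becomes coarser. For any $B$ and $B'$, writing $M=B^{-1}B'$,
\[\bbH_B(T)\le\bbH_{B'}(T)+\I(T;T+BZ\,|\,T+B'Z')\le\bbH_{B'}(T)+\tfrac12\log\det(I+MM^{\mathsf T}).\]

\item[(B3)] Let $S$ be $\R^r$-valued and suppose that $(T,S)$ has a density. The entropy power inequality, applied conditionally on $T_1,\dots,T_n$, gives
\[\bbH(n(T,S))-\bbH(T,S)\ge\bbH(nT)-\bbH(T)+\tfrac r2\log n.\]
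Apply this to $(T+S,S)$, with $S$ an independent nondegenerate Gaussian. It shows that adding $S$ to $T$ does not increase $\bbH(nT)-\bbH(T)$.

\item[(B4)] Suppose that $\h(V+\sqrt2\sigma Z)-\h(V+\sigma Z)\le\theta$. By (A1) the same holds for every $mV$. The entropy power inequality then gives $\h(2mV+\sigma Z)\ge\h(mV+\sigma Z)+\frac r2\log2-\theta$. Hence, for powers of two $n$,
\[\h(nV+\sigma Z)\ge\h(V+\sigma Z)+\bigl(\tfrac r2-O(\theta)\bigr)\log n.\]

\item[(B5)] A variable in $\R^r$ with Fisher information $F$ has differential entropy at least $\frac r2\log(2\pi er/F)$. By \cite{GSV}, applied conditionally on $X$,
\[\frac{\partial}{\partial\log\sigma}\bbH_\sigma(T)=-\E\Var(Z\,|\,T+\sigma Z).\]
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{CS} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{DCT} A. Dembo, T. Cover and J. Thomas, Information theoretic inequalities, \emph{IEEE Trans. Inform. Theory} 37 (1991).
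\bibitem{Fei} Y. Fei, Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma, arXiv:2611.38354.
\bibitem{Fr} G. A. Freiman, \emph{Foundations of a Structural Theory of Set Addition}, Amer. Math. Soc., 1973.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, \emph{Ann. of Math.} 201 (2025).
\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.
\bibitem{GMT} B. Green, F. Manners and T. Tao, Sumsets and entropy revisited, arXiv:2306.13403.
\bibitem{GR} B. Green and I. Z. Ruzsa, Freiman's theorem in an arbitrary abelian group, \emph{J. London Math. Soc.} 75 (2007).
\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, \emph{IEEE Trans. Inform. Theory} 51 (2005).
\bibitem{HKL} K. Hosseini, Z. Kelley and S. Lovett, Improvements and barriers on the Bogolyubov--Ruzsa theorem, arXiv:2612.03344.
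\bibitem{JT} Y. Jing and C.-M. Tran, Convex models and quantitative structures of approximate groups, arXiv:2612.50744.
\bibitem{JB} O. Johnson and A. Barron, Fisher information inequalities and the central limit theorem, \emph{Probab. Theory Related Fields} 129 (2004).
\bibitem{LR} S. Lovett and O. Regev, A counterexample to a strong variant of the polynomial Freiman--Ruzsa conjecture in Euclidean space, arXiv:1612.03332.
\bibitem{MB} M. Madiman and A. Barron, Generalized entropy power inequalities and monotonicity properties of information, \emph{IEEE Trans. Inform. Theory} 53 (2007).
\bibitem{Man} F. Manners, Formulations of the PFR conjecture over $\Z$, arXiv:1709.09738.
\bibitem{Mar} K. Marton, A measure concentration inequality for contracting Markov chains, \emph{Geom. Funct. Anal.} 6 (1996).
\bibitem{Ra} R. Raghavan, Improved bounds for the Freiman--Ruzsa theorem, arXiv:2512.11217.
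\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. SODA} (2012).
\bibitem{Ru} I. Z. Ruzsa, Generalized arithmetical progressions and sumsets, \emph{Acta Math. Hungar.} 65 (1994).
\bibitem{S1} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5 (2012).
\bibitem{S2} T. Sanders, The structure theory of set addition revisited, \emph{Bull. Amer. Math. Soc.} 50 (2013).
\bibitem{T} T. Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010).
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\end{thebibliography}
\end{document}
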